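\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[margin=1.00in]{geometry}
\usepackage{microtype}

\usepackage{amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{heuristic*}{Heuristic}

\numberwithin{equation}{section}

\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\newcommand{\ang}[1]{\left\langle #1 \right\rangle}
\newcommand{\nubdpp}{\nu_{\mathrm{BDPP}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\divi}{div}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
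\newcommand{\cL}{\mathcal L}

\title[Numerical dimensions in Iitaka codimension two]{Numerical dimensions of divisors of Iitaka codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lesieutre constructed a pseudoeffective \(\R\)-divisor \(D\) on a threefold for which \(h^0(X,\floor{mD}+A)\) grows like \(m^{3/2}\). We determine every rate of growth that is possible on a threefold when \(D\) has positive Iitaka dimension. The function is always bounded above and below by multiples of \(m^\alpha\), where \(\alpha\) is one of \(1\), \(3/2\), \(5/3\), \(2\), \(3\), and each value is attained by the anticanonical divisor of a smooth rational threefold. More generally, for divisors of Iitaka dimension \(n-2\) in dimension \(n \geq 3\), the possible exponents are exactly \(n-2\), \(n-3/2\), \(n-4/3\) and \(n-1\).
\end{abstract}

\maketitle

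\section{Introduction}

Let \(D\) be a divisor on a smooth complex projective variety \(X\). For large and divisible \(m\), the dimension \(h^0(X,mD)\) is comparable to an integer power of \(m\), whose exponent is the Iitaka dimension \(\kappa(D)\). Nakayama~\cite{nakayama} defined a numerical counterpart of \(\kappa(D)\) using the function \(h^0(X,\floor{mD}+A)\), where \(A\) is a fixed, sufficiently ample divisor.

This function is less well behaved. Lesieutre~\cite{lesieutre} found an \(\R\)-divisor on a Calabi--Yau threefold for which it grows like \(m^{3/2}\), and related examples appear in \cite{choipark,hoffstenger,jiangwang}. He asked whether it is at least always comparable to a real power of \(m\). Filip, Lesieutre and Tosatti~\cite{flt} showed that it is not: on a threefold, \(\log h^0(X,\floor{mD}+A)/\log m\) can have lower limit \(3/2\) and any upper limit in \([3/2,2]\). These examples are irrational classes, produced by infinite groups of pseudoautomorphisms.

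Our main result is a complete list of the rates of growth on threefolds, under the assumption that some multiple of \(D\) moves. The list contains \(3/2\) and exactly one other fraction, and both are attained by effective Cartier divisors.

\begin{theorem}
\label{threefolds}
Let \(X\) be a smooth projective threefold and \(D\) an \(\R\)-divisor with \(\kappa(D) \geq 1\). There is a number
\[
\alpha \in \left\{ 1,\ \tfrac32,\ \tfrac53,\ 2,\ 3 \right\}
\]
such that for every sufficiently ample \(A\) there are constants \(C_1,C_2>0\) with
\[
C_1 m^{\alpha} < h^0(X,\floor{mD}+A) < C_2 m^{\alpha}
\]
for all large \(m\). Each of the five values occurs for \(D=-K_X\) on a smooth rational threefold.
\end{theorem}

The values \(3/2\) and \(5/3\) are both obtained by blowing up a single smooth curve in \(\P^2 \times \P^1\). In higher dimensions we obtain the same classification in Iitaka codimension two, and a gap in every codimension. We write \(\asymp\) for a two-sided estimate as in Theorem~\ref{threefolds}.

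\begin{theorem}
\label{general}
Let \(X\) be a smooth projective variety of dimension \(n \geq 3\), let \(D\) be an \(\R\)-divisor with \(\kappa(D)=d\), where \(1 \leq d<n\), and let \(A\) be sufficiently ample.
\begin{enumerate}
\item Either \(h^0(X,\floor{mD}+A) \asymp m^d\), or \(h^0(X,\floor{mD}+A) \geq c\, m^{d+1/(n-d)}\) for some \(c>0\) and all large \(m\).
\item If \(d=n-2\), then \(h^0(X,\floor{mD}+A) \asymp m^{d+\theta}\) for some \(\theta \in \{0,\frac12,\frac23,1\}\). For every \(n\), each value of \(\theta\) occurs for \(D=-K_X\) on a smooth rational variety.
\end{enumerate}
\end{theorem}

The number \(\theta\) is determined by the normal bundles of certain curves in the generic fiber of the Iitaka fibration; see Theorem~\ref{precise}. Roughly, the value \(1/2\) comes from the abelian part of the generalized Jacobian of such a curve, and \(2/3\) from its toric part. The latter phenomenon has an analytic relative in the work of Ueda~\cite{ueda} and Koike~\cite{koike} on nodal curves whose normal bundle is flat but not unitary.

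\section{Preliminaries}

We work over \(\C\). Divisors are integral unless stated otherwise, and the Iitaka dimension of an \(\R\)-divisor is defined using the systems \(|\floor{mD}|\). The letters \(c\) and \(C\) denote positive constants which may change from line to line. Neither they nor the constants implicit in \(O(\cdot)\) depend on \(m\) or on the auxiliary parameters \(j,k,t\).

\begin{definition}
\label{exponent}
An \(\R\)-divisor \(D\) has \emph{growth exponent} \(\alpha\) if
\begin{itemize}
\item[(U)] for every divisor \(A\), we have \(h^0(X,\floor{mD}+A) = O(m^\alpha)\);
\item[(L)] for some divisor \(A\), we have \(h^0(X,\floor{mD}+A) \geq cm^\alpha\) for all large \(m\).
\end{itemize}
In this case \(h^0(X,\floor{mD}+A) \asymp m^\alpha\) for every sufficiently ample \(A\).
\end{definition}

We will reduce both theorems to the following situation.

\begin{definition}
A \emph{fibered pair} consists of a surjective morphism \(f : X \to Y\) with connected fibers between smooth projective varieties, and a reduced divisor \(N=\sum N_i\), possibly zero, whose components dominate \(Y\). We require that \(1 \leq d = \dim Y < \dim X\), and that \(N\) is not big on a very general fiber \(S\). We write \(H\) both for a very ample divisor on \(Y\) and for its pullbacks.

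The pair is \emph{prepared} if \(S\) is a surface and there is a reduced divisor \(\Delta \subset Y\) such that:
\begin{enumerate}
\item over \(Y^\circ = Y \setminus \Delta\), the map \(f\) is smooth, each \(N_i \to Y\) is smooth with connected fibers, no three of the \(N_i\) meet, and each component of \(N_i \cap N_l\) (\(i \neq l\)) is a section;
\item \(N+f^\ast\Delta\) has simple normal crossing support.
\end{enumerate}
\end{definition}

By (2), no stratum of \(N\) is contained in \(f^{-1}(\Delta)\). Thus no three of the \(N_i\) meet anywhere, and every component of \(N_i \cap N_l\) maps birationally to \(Y\).

\begin{lemma}
\label{reduction}
Let \(D\) be an \(\R\)-divisor with \(\kappa(D)=d\) on a smooth projective \(n\)-fold, where \(1 \leq d<n\). There is an \(n\)-dimensional fibered pair with \(\dim Y=d\) such that, for every \(\alpha\), each of \textup{(U)} and \textup{(L)} holds for \(D\) if and only if it holds for \(H+N\). If \(d=n-2\), the pair can be taken to be prepared.
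\end{lemma}

\begin{proof}
Changing \(\floor{mD}\) by divisors from a finite set affects neither condition. We may therefore pass to a multiple and assume that \(D\) is effective. Call two effective \(\R\)-divisors \emph{comparable} if each is bounded above by a multiple of the other, up to linear equivalence. The conditions are the same for comparable divisors, so we may assume that \(D\) is integral.

The conditions are also invariant under pullback by a generically finite surjection \(g : X' \to X\). Indeed, \(\cO_X \subset g_\ast\cO_{X'}\), and for any \(A'\) the torsion-free sheaf \(g_\ast \cO_{X'}(A')\) embeds in some \(\cO_X(A)^{\oplus r}\).

After resolving the Iitaka fibration we have \(f : X \to Y\), and \(H\) is bounded above by a multiple of \(D\). Every vertical divisor is bounded above by a multiple of \(H\). So \(D\) is comparable to \(H+N\), where \(N\) is the reduced horizontal part of \(D\). If \(N|_S\) were big, then \(bH+N\) would be big for large \(b\), contrary to \(d<n\).

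If \(d=n-2\), take a log resolution of \(N\) on the geometric generic fiber. The resolution, and the components and nodes of the preimage of \(N\), are defined over a finite extension of \(\C(Y)\). Choose smooth projective models dominating \(X\) and \(Y\). Choose \(\Delta\) so that over \(Y^\circ\) condition (1) holds and the new \(N\) has simple normal crossings. Finally, take a log resolution of \(N+f^\ast\Delta\) which is an isomorphism over \(Y^\circ\). The new \(H+N\) is comparable to the pullback of the old one.
\end{proof}

Fix a prepared pair. The intersection matrix of the curves \(N_i|_S\) is negative semidefinite. For if a combination of them had positive square, so would the effective combination obtained by taking absolute values of the coefficients, and \(N|_S\) would be big. By the Perron--Frobenius theorem, each connected component of \(N\) is either negative definite on \(S\), or has a one-dimensional kernel. In the second case the kernel is spanned by a primitive divisor
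\[
V=\sum a_iN_i
\]
with \(a_i>0\) for every \(N_i\) in that component. We call such a \(V\) \emph{parabolic}. Its \emph{dual graph} has a vertex for each of its components \(N_i\), and an edge for each component \(Z\) of an intersection \(N_i \cap N_l\).

\begin{definition}
\label{type}
A parabolic divisor \(V\) has \emph{type \(\frac12\)} if, for some component \(N_i\) of \(V\), the class \(V|_{N_i}\) is not numerically equivalent to a \(\Q\)-divisor on \(N_i\) which is vertical over \(Y\).

Otherwise, since vertical divisors on \(N_i\) are pullbacks over \(Y^\circ\), we can write
\begin{equation}
\label{vertical}
V|_{N_i} \equiv R_i + f^\ast M_i,
\end{equation}
where \(R_i\) is a \(\Q\)-divisor on \(N_i\) supported over \(\Delta\), and \(M_i\) is a \(\Q\)-divisor on \(Y\). To an edge \(Z\), oriented from \(N_i\) to \(N_l\), we attach the \(\Q\)-divisor
\[
\delta_Z = f_\ast\left( R_i|_Z - R_l|_Z \right)
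\]
on \(Y\). We say that \(V\) has \emph{type \(1\)} if the \(\delta_Z\) sum to zero around every cycle of the dual graph, and \emph{type \(\frac23\)} if they do not.
\end{definition}

Adding pullbacks from \(Y\) to the \(R_i\) does not change the sums around cycles. That the type is independent of all choices will follow from Theorem~\ref{precise}, applied to the support of \(V\).

\section{Main examples}

All of our examples are computed by the following theorem, which is proved in Sections~\ref{lower} and~\ref{upper}.

\begin{theorem}
\label{precise}
For a prepared pair, let \(\theta\) be the largest type of a parabolic divisor, or \(0\) if there is none. Then \(H+N\) has growth exponent \(d+\theta\).
\end{theorem}

In the examples below \(Y=\P^1\), with coordinate \(z\), and \(H\) is a fiber.

\begin{example}
\label{nodal}
Let \(Q \subset \P^2\) be the nodal cubic \(x^3+y^3=xyw\). It is parametrized by \(\nu(\zeta)=[\zeta:\zeta^2:1+\zeta^3]\), and the node is \(\nu(0)=\nu(\infty)\). The map \(\zeta \mapsto (\nu(\zeta),\zeta^9)\) embeds \(\P^1\) in \(\P^2 \times \P^1\). Let \(X\) be the blow-up of its image, and \(N\) the strict transform of \(Q \times \P^1\). Then \(-K_X \sim N+2H\).

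On the generic fiber, \(N\) is a copy of \(Q\) with self-intersection \(0\). Its normal bundle is given by the divisor of the function
\[
\frac{(1+\zeta^3)^3}{\zeta^9-z},
\]
which is supported away from the node. This function has values \(-1/z\) and \(1\) at the two preimages of the node. So the normal bundle is trivial on the normalization, with gluing constant \(-z^{\pm1}\).

To prepare the pair, we blow up the node of the generic fiber; no base change is needed. The pullback of \(N\) has horizontal part \(V=N_1+2N_2\), whose dual graph is a cycle of length two. Choose a rational section \(s_i\) of \(\cO_{N_i}(V)\) which is a generator on the generic fiber. Up to pullbacks from \(Y\), we can take \(R_i=\divi (s_i)\), so that \(\delta_Z=\divi\left((s_1/s_2)|_Z\right)\). The sum around the cycle is \(\pm\divi(z) \neq 0\). Hence \(V\) has type \(\frac23\), and
\[
h^0(X,-mK_X+A) \asymp m^{5/3}.
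\]
\end{example}

\begin{example}
\label{elliptic}
A general surface \(N_0 \subset \P^2 \times \P^1\) of bidegree \((3,1)\) is the blow-up of \(\P^2\) at the nine base points of a pencil of cubics, and all of its fibers over \(\P^1\) are irreducible. Write \(h,e_1,\ldots,e_9\) for the usual classes. Let \(X\) be the blow-up of \(\P^2 \times \P^1\) along a smooth curve in \(|4h-e_1-e_2-e_3|\), and let \(N \cong N_0\) be the strict transform of \(N_0\). Then \(-K_X \sim N+H\), and
\[
N|_N \sim H-(h-e_1-e_2-e_3).
\]
This class has degree \(0\) on the fibers, so \(N\) is parabolic. It has square \(-2\), while every vertical divisor on \(N\) has square \(0\). Hence \(N\) has type \(\frac12\), and this persists on a prepared model. We obtain
\[
h^0(X,-mK_X+A) \asymp m^{3/2}.
\]
\end{example}

\begin{example}
\label{products}
Let \(X=S \times \P^1\), where \(S\) is the blow-up of \(\P^2\) at ten, respectively nine, very general points of a smooth cubic. With ten points there is no parabolic divisor, and \(-K_X\) has growth exponent \(1\). With nine points there is one of type \(1\), and the exponent is \(2\).
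\end{example}

In all of these cases \(\kappa(-K_X)=1\). In the first two this is because the exponent is less than \(2\), and in the last because \(\kappa(-K_S)=0\).

\begin{heuristic*}
On the generic fiber, \(jV+A\) has about \(j\) independent sections. If their denominators can be cleared by adding \(mH\), we expect \(jm^d\) sections on \(X\). The question is how large \(m\) must be in terms of \(j\).

In type \(\frac12\), the cost is the N\'eron--Tate height of \(jV|_{N_i}\), which is a multiple of \(j^2\). In type \(\frac23\) this height vanishes, but the two sides of a node disagree by \(j\delta_Z\). Suppose we require the coefficient of each pole of order \(p\) to vanish to order about \(pk\) along the bad fibers. This uses up \(jk\) copies of \(H\). The disagreement then excludes only a triangle of monomials with sides \(j\) and \(j/k\). The total cost \(jk+j^2/k\) is smallest when \(k=\sqrt{j}\), which suggests \(j \approx m^{2/3}\).
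\end{heuristic*}

\section{Lower bounds}
\label{lower}

The first two lemmas apply to any fibered pair. Together they are a form of Siegel's lemma over the function field of \(Y\).

Call a coherent sheaf \(\cE\) on \(Y\) \emph{\(b\)-bounded} if it has a finite filtration whose quotients embed in \(\cO_Y(bH)\). This property passes to subsheaves and extensions, and it implies
\begin{equation}
\label{boundedcount}
h^0(Y,\cE(mH)) \leq \rk(\cE)\, h^0(Y,(m+b)H).
\end{equation}

\begin{lemma}
\label{bounded}
Let \(g : T \to Y\) be a surjection from a smooth projective variety, and let \(L_1,\ldots,L_q\) be divisors on \(T\). There is an integer \(C\) such that \(g_\ast\cO_T(L)\) is \(Cj\)-bounded whenever \(j \geq 1\) and \(L=\sum l_aL_a\) with \(|l_a| \leq j\).
\end{lemma}

\begin{proof}
Suppose first that \(g\) is generically finite. Then \(H\) is big on \(T\), so \(CjH-L\) is linearly equivalent to an effective divisor. Thus \(g_\ast\cO_T(L)\) embeds in \((g_\ast\cO_T)(CjH)\). Since \(g_\ast\cO_T\) embeds in a sum of copies of some \(\cO_Y(bH)\), the claim follows.

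Otherwise, let \(T' \subset T\) be a smooth irreducible very ample divisor. Computing degrees on a general fiber shows that \(g_\ast\cO_T(L-CjT')=0\). So \(g_\ast\cO_T(L)\) has a filtration whose quotients embed in the sheaves \(g_\ast\cO_{T'}(L-pT')\) with \(0 \leq p<Cj\). We conclude by induction on \(\dim T\).
\end{proof}

\begin{lemma}
\label{siegel}
Let \(e=\dim S\). Suppose that \(A-K_X\) is ample, and that \(r_j=\rk f_\ast\cO_X(jN+A)\) is at least \(cj\) for all large \(j\). Then \(H+N\) satisfies \textup{(L)} with \(\alpha=d+1/e\).
\end{lemma}

\begin{proof}
Choose a smooth irreducible very ample divisor \(T\) with \(N+T\) ample, and consider
\[
0 \to f_\ast\cO_X(jN+A) \to f_\ast\cO_X(j(N+T)+A) \to \mathcal Q \to 0.
\]
The middle term has rank \(p_j=O(j^e)\). The sheaf \(\mathcal Q\) has rank \(p_j-r_j\), and it is \(Cj\)-bounded by Lemma~\ref{bounded} applied to \(T\).

Let \(1 \leq j \leq m\), and put \(v=H^d/d!\), computed on \(Y\). By Kodaira vanishing, the function \(h^0(X,mH+j(N+T)+A)\) is a polynomial in \((j,m)\) of total degree at most \(d+e\). For fixed \(j\) it is the Hilbert polynomial of the middle term. It therefore equals \(p_jvm^d+O(j^{e+1}m^{d-1})\). On the other hand, \eqref{boundedcount} gives
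\[
h^0(Y,\mathcal Q(mH)) \leq (p_j-r_j)vm^d+O(j^{e+1}m^{d-1}).
\]
Subtracting,
\[
h^0(X,mH+jN+A) \geq r_jvm^d-Cj^{e+1}m^{d-1}.
\]
Now take \(j=\floor{\epsilon m^{1/e}}\) with \(\epsilon>0\) small.
\end{proof}

For a prepared pair with a parabolic divisor, this will give the exponent \(d+\frac12\). The next lemma improves on it for the other two types.

\begin{lemma}
\label{construction}
If a prepared pair has a parabolic divisor \(V\) of type \(\theta \in \{\frac23,1\}\), then \(H+N\) satisfies \textup{(L)} with \(\alpha=d+\theta\).
\end{lemma}

\begin{proof}
Suppose first that \(V\) has type \(1\). Adding pullbacks of \(\Q\)-divisors supported on \(\Delta\) to the \(R_i\), and adjusting the \(M_i\), we may assume that every \(\delta_Z\) is zero. Then \(R_i|_Z-R_l|_Z\) is exceptional for the birational morphism \(Z \to Y\). It is also numerically trivial over \(Y\), by \eqref{vertical}. The negativity lemma gives
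\begin{equation}
\label{agree}
R_i|_Z=R_l|_Z \qquad \text{for every edge \(Z\), if \(V\) has type \(1\).}
\end{equation}

We now treat both types together. For an integer \(k\), define a \(\Q\)-divisor on each component \(N_i\) of \(V\) by
\[
\Theta_i=\frac{1}{a_i}\left(R_i+kf^\ast\Delta|_{N_i}\right).
\]
Let \(u\) be a component of \(N_i \cap f^{-1}(\Delta)\), and let \(k_u\) be its coefficient in \(\Theta_i\). There is a positive integer \(k_0\) such that \(ck \leq k_u \leq Ck\) for all \(u\) and all \(k \geq k_0\); we assume from now on that \(k \geq k_0\). Locally \(u=\{x=z=0\}\), where \(x\) defines \(N_i\) and \(z\) defines a component of \(f^{-1}(\Delta)\). Let \(w_u\) be the monomial valuation with \(w_u(x)=k_u\) and \(w_u(z)=1\).

For an effective divisor \(B=\sum b_iN_i\) supported on \(V\), let \(\cF_B \subset \cO_X(B)\) be the subsheaf of rational functions satisfying \(w_u \geq 0\) along every \(u\). Note that \(\cF_0=\cO_X\). We pass from \(0\) to \(jV\) by adding one component at a time, going through \(V,2V,\ldots\) in turn. Each step has the form \(\cF_{B-N_i} \subset \cF_B\), where
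\[
B=pV+B_0, \qquad 0 \leq p<j, \qquad 0 \leq B_0 \leq V.
\]

\emph{The quotient at one step.} Consider a point of an edge \(Z \subset N_i \cap N_l\). Let \(x,y,z_1,\ldots,z_s\) be local equations for \(N_i\), \(N_l\) and the components of \(f^{-1}(\Delta)\) through the point. Let \(k_{ia}\) and \(k_{la}\) be the coefficients of \(\{z_a=0\}\) in \(\Theta_i\) and \(\Theta_l\). The sheaf \(\cF_B(-B)\) is locally an intersection of monomial ideals. Hence \(\cF_B\) is generated by the monomials
\[
x^{-\alpha}y^{-\beta}\prod_a z_a^{\gamma_a}, \qquad \alpha \leq b_i, \quad \beta \leq b_l, \quad \gamma_a \geq \max(0,\alpha k_{ia},\beta k_{la}).
\]
At the other points of \(N_i\) the same holds with \(y\) omitted. Taking \(\alpha=b_i\), we find
\[
\cF_B/\cF_{B-N_i} \cong \cO_{N_i}\left(B|_{N_i}-\ceil{b_i\Theta_i}\right) \otimes \cI,
\]
where \(\cI\) is an ideal sheaf which is trivial away from the edges. Along \(Z\), the filtration of \(\cO_{N_i}/\cI\) by powers of \(y\) has quotients \(\cO_{E_q}(-qZ)\) for \(0 \leq q<b_l\). Here \(E_q\) is the positive part of the divisor
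\[
\ceil{(b_l-q)\Theta_l}|_Z-\ceil{b_i\Theta_i}|_Z.
\]

Both \(b_i/a_i\) and \(b_l/a_l\) lie in \([p,p+1]\), so
\[
b_l\Theta_l|_Z-b_i\Theta_i|_Z=p\,(R_l|_Z-R_i|_Z)+O(k).
\]
Put \(\lambda=j+k\) in type \(\frac23\), and \(\lambda=k\) in type \(1\). Using \eqref{agree} in the second case, we see that the coefficients of \(E_q\) are \(O(\lambda)\), and that \(E_q=0\) for \(q \geq C\lambda/k\). Thus the coefficients of all the \(E_q\) add up to \(O(\lambda^2/k)\).

\emph{Counting sections.} Assume that
\begin{equation}
\label{budget}
m \geq C_0\max(jk,\lambda^2/k)
\end{equation}
for a large constant \(C_0\). Put \(L=(mH+A+B)|_{N_i}-\ceil{b_i\Theta_i}\) and \(\tau=b_i/a_i\). By \eqref{vertical},
\[
L \equiv A|_{N_i}+\Big(B_0|_{N_i}-(\tau-p)R_i-\ceil{b_i\Theta_i}+b_i\Theta_i\Big)+f^\ast\left(mH+pM_i-\tau k\Delta\right).
\]
The middle term stays in a bounded set of numerical classes. By \eqref{budget}, the last term is the sum of \(\floor{m/2}H\) and a nef class. So we can fix \(A\), independently of \(j,k,m\), such that \(A-K_X\) is ample and
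\[
L-\floor{m/2}H-K_{N_i}-(d+1)A_i
\]
is ample at every step, where \(A_i\) is a fixed very ample divisor on \(N_i\). Then \(h^1(N_i,L)=0\) by Kodaira vanishing. Moreover \(L-\floor{m/2}H\) is globally generated by Castelnuovo--Mumford regularity, and so \(h^0(N_i,L) \geq cm^d\).

The sheaf \(\cO_{N_i}(L) \otimes \cO_{N_i}/\cI\) has a filtration with \(O(\lambda^2/k)\) quotients. Each is a line bundle, with numerical class of size \(O(m)\), on one of the finitely many components of the divisors \(Z \cap f^{-1}(\Delta)\). These components have dimension \(d-1\), so each quotient has \(O(m^{d-1})\) independent sections. Writing \(\chi_1=h^0-h^1\), we obtain
\[
\chi_1(\cI(L)) = h^0(N_i,L)-h^0\left(\cO_{N_i}(L) \otimes \cO_{N_i}/\cI\right) \geq cm^d-C\frac{\lambda^2}{k}m^{d-1} \geq \frac{c}{2}m^d,
\]
provided that \(C_0\) is large enough.

For a short exact sequence \(0 \to \cF' \to \cF \to \cF'' \to 0\), the long exact sequence gives \(\chi_1(\cF) \geq \chi_1(\cF')+\chi_1(\cF'')\). Also \(h^1(X,mH+A)=0\). Adding up the steps, of which there are at least \(j\), we get
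\[
h^0(X,mH+jV+A) \geq \chi_1\left(\cF_{jV}(mH+A)\right) \geq cjm^d.
\]
In type \(\frac23\), take \(k=\ceil{m^{1/3}}\) and \(j=\floor{\epsilon m^{2/3}}\). In type \(1\), take \(k=k_0\) and \(j=\floor{\epsilon m}\). If \(\epsilon\) is small and \(m\) is large, then \eqref{budget} holds and \(jV \leq mN\).
\end{proof}

\section{Upper bounds}
\label{upper}

Fix a prepared pair. It is enough to prove (U) when \(A\) is very ample. For each \(m\), choose a general element \(s_m\) of \(H^0(X,m(H+N)+A)\), and view it as a rational section of \(\cO_X(mH+A)\). Let \(B=\sum b_iN_i\) be its divisor of poles. Then \(0 \leq b_i \leq m\) and
\[
H^0(X,m(H+N)+A)=H^0(X,mH+B+A).
\]
As a section of \(mH+B+A\), the element \(s_m\) does not vanish identically on any \(N_i\).

\begin{lemma}
\label{poles}
We have \(B=\sum_V j_VV+B'\), where the sum is over the parabolic divisors, \(0 \leq j_V \leq m\), and \(B'\) has bounded coefficients. Moreover
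\[
h^0(X,m(H+N)+A) \leq C\Big(1+\sum_V j_V\Big)m^d.
\]
\end{lemma}

\begin{proof}
Intersection numbers in this proof are taken on \(S\). Since \(s_m\) is nonzero on \(N_i\), we have \(B \cdot N_i \geq -A \cdot N_i\). If \(B_1\) is the part of \(B\) on a negative definite component, this gives \(-B_1^2 \leq A \cdot B_1\), so \(B_1\) is bounded. On the support of a parabolic \(V\) we have \(\sum a_i(B \cdot N_i)=0\). The numbers \(B \cdot N_i\) are bounded below, and hence bounded. So this part of \(B\) is bounded modulo the kernel \(\R V\), which proves the first claim.

As \(B|_S\) is not big, \(h^0(S,B-A)=0\). Restricting to a smooth curve in \(|2A|\) on \(S\) gives \(h^0(S,B+A)=O(1+\sum j_V)\). This bounds the rank of \(f_\ast\cO_X(B+A)\). That sheaf is \(Cm\)-bounded by Lemma~\ref{bounded}, and we apply \eqref{boundedcount}.
\end{proof}

It remains to show that \(j_V=O(m^\theta)\) when \(V\) has type \(\theta \in \{\frac12,\frac23\}\). We first reduce to dimension three. Let \(Y_1 \subset Y\) be a very general complete intersection curve of members of \(|H|\). By Bertini's theorem, the pair restricts to a prepared pair over \(Y_1\). Each of the countably many sections \(s_m\) remains nonzero on each restricted \(N_i\).

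\begin{lemma}
\label{restrict}
If \(V\) has type \(\frac12\) or \(\frac23\), then its restriction over \(Y_1\) has the same type.
\end{lemma}

\begin{proof}
In type \(\frac23\), restrict the \(R_i\). The curve \(Y_1\) meets every component of \(\Delta\) transversally, at points over which the maps \(Z \to Y\) are isomorphisms. So a nonzero sum of the \(\delta_Z\) remains nonzero.

For type \(\frac12\), let \(g : N_i^\circ \to Y^\circ\) be the restriction of \(f\), and put \(v=V|_{N_i}\). Since \(v\) has degree zero on the fibers, the Leray spectral sequence assigns to it a class \([v] \in H^1(Y^\circ,R^1g_\ast\Q)\). This class is zero exactly when \(v|_{N_i^\circ}=g^\ast\beta\) for some \(\beta \in H^2(Y^\circ,\Q)\).

That is the case if \(v\) is numerically vertical. Conversely, such a \(\beta\) is proportional to \(g_\ast(v \cdot A)\), so it is the class of a \(\Q\)-divisor. The kernel of \(H^2(N_i,\Q) \to H^2(N_i^\circ,\Q)\) is spanned by divisors over \(\Delta\), and therefore \(v\) is numerically vertical.

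The same criterion holds over \(Y_1\). By the Lefschetz theorem, \(\pi_1(Y_1 \cap Y^\circ) \to \pi_1(Y^\circ)\) is surjective. Hence restriction is injective on \(H^1\) with local coefficients, and \([v]\) remains nonzero.
\end{proof}

For the next three lemmas, we assume that \(Y\) is a curve, fix \(V\), and write \(j=j_V\). The first is a geometric form of N\'eron's square-root estimate for the height associated to an algebraically trivial divisor (see~\cite{lang}).

\begin{lemma}
\label{half}
If \(V\) has type \(\frac12\), then \(j=O(m^{1/2})\).
\end{lemma}

\begin{proof}
We work on a surface \(N_i\) on which \(v=V|_{N_i}\) is not numerically vertical. By Zariski's lemma, we can add a vertical \(\Q\)-divisor to \(v\) to obtain a class \(v'\) orthogonal to all vertical curves. Adding a multiple of \(H\), we also arrange that \(v' \cdot A=0\). Then \(v' \not\equiv 0\), and \(v' \cdot v=v'^2<0\) by the Hodge index theorem.

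We claim that every effective divisor \(\Gamma\) on \(N_i\) satisfies
\begin{equation}
\label{neron}
(v' \cdot \Gamma)^2 \leq C(H \cdot \Gamma)(A \cdot \Gamma).
\end{equation}
By the Cauchy--Schwarz inequality we may assume that \(\Gamma\) is an irreducible curve, and we may assume that it is horizontal. Write \(\Gamma \equiv aH+bA+\Gamma_0\), with \(\Gamma_0\) orthogonal to \(H\) and \(A\). Then \(b=(H \cdot \Gamma)/(H \cdot A)\) and
\[
\Gamma^2=2b(A \cdot \Gamma)-b^2A^2+\Gamma_0^2.
\]
By adjunction, \(\Gamma^2 \geq -2-K_{N_i} \cdot \Gamma \geq -C(A \cdot \Gamma)\). Since \(H \cdot \Gamma \geq 1\), it follows that \(-\Gamma_0^2 \leq C(H \cdot \Gamma)(A \cdot \Gamma)\). Now \(v' \cdot \Gamma=v' \cdot \Gamma_0\), and \(A^\perp\) is negative definite, so \eqref{neron} holds.

Apply this to the divisor of \(s_m\) on \(N_i\), whose class is \(mH+jv+O(1)\). The right side of \eqref{neron} is \(O(m)\), while \(v' \cdot \Gamma=jv'^2+O(1)\).
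\end{proof}

Suppose now that \(V\) has type \(\frac23\). We study \(s_m\) through its monomial valuations near one bad fiber, a standard viewpoint in non-Archimedean potential theory (see~\cite{bfj}).

Choose a point \(o \in Y\) which appears in the sum of the \(\delta_Z\) around some cycle, and put \(F=f^\ast o\). Let \(\mathcal U\) be the set of components of the curves \(N_i \cap F\), for \(N_i\) in \(V\). Each \(u \in \mathcal U\) is a smooth curve lying on a unique \(N_i\) and on a unique component \(G\) of \(F\). Let \(\mu_u\) be the multiplicity of \(G\) in \(F\), and write the coefficient of \(u\) in \(R_i\) as \(\mu_u\rho_u\).

A point \(p \in u\) which lies on a third component of \(N+F\) is of one of two kinds. In each case it determines a second curve \(u' \in \mathcal U\), a shift \(\delta_{u,p}\), and a weight \(\omega_{u,p}(r)\), defined for large real \(r\).
\begin{itemize}
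\item The point \(p\) is \emph{inner} if it lies on another component of \(F\). Then \(u'\) is the other component of \(N_i \cap F\) through \(p\), and we put
\[
\delta_{u,p}=0, \qquad \omega_{u,p}(r)=a_i\mu_u\mu_{u'}.
\]
\item The point \(p\) is \emph{outer} if it lies on an edge \(Z \subset N_i \cap N_l\). Then \(u'\) is the component of \(N_l \cap G\) through \(p\). We have \(\mu_u=\mu_{u'}=1\), because \(Z\) is a section, and we put
\[
\delta_{u,p}=\rho_u-\rho_{u'}, \qquad \omega_{u,p}(r)=\frac{a_ia_l}{r+\rho_u}.
\]
Thus \(\delta_{u,p}\) is the coefficient of \(o\) in \(\delta_Z\).
\end{itemize}
For a collection \(\phi=(\phi_u)_{u \in \mathcal U}\) of functions of \(r\), define
\[
(\cL\phi)_u(r)=\sum_{p \in u}\omega_{u,p}(r)\left(\phi_{u'}(r+\delta_{u,p})-\phi_u(r)\right).
\]
We have \(\delta_{u',p}=-\delta_{u,p}\) and \(\omega_{u',p}(r+\delta_{u,p})=\omega_{u,p}(r)\). So a change of variables shows that
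\begin{equation}
\label{symmetric}
\ang{\cL\phi,\psi}=\ang{\phi,\cL\psi}, \qquad \text{where } \ang{\phi,\psi}=\sum_u\int\phi_u\psi_u\,dr,
\end{equation}
whenever the functions are continuous and \(\psi\) is supported in a bounded interval of large values of \(r\).

Trivialize \(H\) near \(F\), so that \(s_m\) becomes a rational section of \(\cO_X(A)\) with poles only along \(N\). At a point of \(u\), take analytic coordinates \(x,y,z\) such that \(N_i=\{x=0\}\), \(G=\{z=0\}\), and \(y\) defines the third component if there is one. In a local trivialization of \(A\), expand
\[
s_m=\sum s_{\alpha\beta\gamma}\,x^{-\alpha}y^{-\beta}z^{-\gamma},
\]
and set
\begin{equation}
\label{phidef}
\phi_u(r)=\max\left\{\frac{\alpha(r+\rho_u)}{a_i}+\frac{\gamma}{\mu_u} \ :\ s_{\alpha\beta\gamma} \neq 0\right\}.
\end{equation}
This is the negative of a monomial valuation of \(s_m\) along \(u\), so it depends on neither the point nor the coordinates.

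Every term has \(\alpha \leq b_i\) and \(\gamma \leq 0\). There is also a term with \(\alpha=b_i\) in which \(-\gamma\) is the coefficient of \(u\) in the divisor of \(s_m\) on \(N_i\). That divisor is effective and has degree \(O(m)\) with respect to \(A\). Since \(b_i/a_i=j+O(1)\) and \(j \leq m\), we conclude that
\begin{equation}
\label{almostlinear}
\phi_u(r)=jr+O(m+r).
\end{equation}

\begin{lemma}
\label{subharmonic}
The functions \eqref{phidef} satisfy \((\cL\phi)_u(r) \geq -C\) for all \(r \geq r_0\) outside a countable set, where \(r_0\) and \(C\) are independent of \(m\).
\end{lemma}

\begin{proof}
Take \(r_0>\max_u|\rho_u|\), and suppose that \(r+\rho_u\) is irrational. The maximum in \eqref{phidef} is then attained by a unique pair \((\alpha,\gamma)\). Put \(\tau=\alpha/a_i\), so that
\[
\gamma=\mu_u\left(\phi_u(r)-\tau(r+\rho_u)\right).
\]
The leading coefficients \(\sum_\beta s_{\alpha\beta\gamma}y^{-\beta}\) glue to a nonzero rational section of \(\cO_u(A+\alpha N_i+\gamma G)\). Indeed, a change of coordinates multiplies \(x\) and \(z\) by units, and any term containing an extra factor of \(x\) or \(z\) has larger valuation. This section is regular away from the inner and outer points. If \(-\beta_p\) is its order at such a point \(p\), then
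\begin{equation}
\label{degree}
(A+\alpha N_i+\gamma G) \cdot u+\sum_{p \in u}\beta_p \geq 0.
\end{equation}

The monomial \(x^{-\alpha}y^{-\beta_p}z^{-\gamma}\) occurs in the expansion of \(s_m\) at \(p\), and so it gives a lower bound for \(\phi_{u'}\). At an inner point the bound is \(\phi_{u'}(r) \geq \tau(r+\rho_{u'})+\beta_p/\mu_{u'}\). At an outer point it is \(\phi_{u'}(r+\delta_{u,p}) \geq \beta_p(r+\rho_u)/a_l+\gamma\).

From \(F \cdot u=0\) we get
\[
\mu_u\,G \cdot u=-\sum_{\text{inner}}\mu_{u'}, \qquad R_i \cdot u=\sum_{\text{inner}}\mu_{u'}(\rho_{u'}-\rho_u).
\]
We also have \(V \cdot u=a_iN_i \cdot u+\sum_{\text{outer}}a_l\). The two lower bounds therefore yield
\begin{align*}
\gamma\,G \cdot u+\sum_{\text{inner}}\beta_p &\leq \sum_{\text{inner}}\mu_{u'}\left(\phi_{u'}(r)-\phi_u(r)\right)-\tau\,R_i \cdot u, \\
\alpha\,N_i \cdot u+\sum_{\text{outer}}\beta_p &\leq \sum_{\text{outer}}\frac{a_l}{r+\rho_u}\left(\phi_{u'}(r+\delta_{u,p})-\phi_u(r)\right)+\tau\,V \cdot u.
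\end{align*}
By \eqref{vertical}, \(V \cdot u=R_i \cdot u\). Adding the two inequalities, multiplying by \(a_i\mu_u\), and using \eqref{degree}, we find that \((\cL\phi)_u(r) \geq -a_i\mu_u\,A \cdot u\).
\end{proof}

\begin{lemma}
\label{twothirds}
If \(V\) has type \(\frac23\), then \(j=O(m^{2/3})\).
\end{lemma}

\begin{proof}
The discussion above remains valid if we add real multiples of \(F|_{N_i}\) to the \(R_i\). Choose these multiples so as to minimize \(\sum a_ia_l\delta_{u,p}^2\), summed over the outer points. By the choice of \(o\), the \(\delta_{u,p}\) are still not all zero. If we put
\[
\sigma_u=\sum_{p \in u\text{ outer}}a_ia_l\delta_{u,p},
\]
then minimality says that \(\sum_{u \subset N_i}\sigma_u=0\) for each \(i\). The curve \(N_i \cap F\) is connected, and the image of the Laplacian of a connected weighted graph consists of all vectors with sum zero. So there are constants \(g_u\) with
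\[
\sum_{p \in u\text{ inner}}a_i\mu_u\mu_{u'}(g_{u'}-g_u)=-\sigma_u \qquad (u \in \mathcal U).
\]

Fix a nonzero smooth function \(\eta_0 \geq 0\) supported in \([1,2]\). For a large parameter \(t\), let \(\eta(r)=\eta_0(r/t)\), and define
\[
\psi_u(r)=\eta\left(r+\frac{g_u}{r}\right)
\]
for \(r \geq t/2\), extended by zero. These functions are smooth and nonnegative, and both \(\psi\) and \(\cL\psi\) are supported in \([t/2,3t]\).

We have \(\eta'=O(t^{-1})\) and \(\eta''=O(t^{-2})\), so that \(\psi_u=\eta+g_u\eta'/r+O(t^{-4})\). The inner points therefore contribute \(-\sigma_u\eta'/r+O(t^{-4})\) to \((\cL\psi)_u\). At an outer point,
\[
\psi_{u'}(r+\delta_{u,p})-\psi_u(r)=\delta_{u,p}\,\eta'(r)+O(t^{-2}),
\]
so the outer points contribute \(\sigma_u\eta'/r+O(t^{-3})\). Thus
\begin{equation}
\label{almostharmonic}
\cL\psi=O(t^{-3}).
\end{equation}

Next let \(\ell_u(r)=r\) for all \(u\). Then \((\cL\ell)_u=\sigma_u/(r+\rho_u)\). Combining the two terms that belong to each outer point gives
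\[
\sum_u(\cL\ell)_u(r)=-\sum_{p\text{ outer}}\frac{a_ia_l\,\delta_{u,p}^2}{(r+\rho_u)(r+\rho_{u'})} \leq -\frac{c}{r^2}.
\]
Since \(\psi_u=\eta+O(t^{-2})\), it follows that \(\ang{\cL\ell,\psi} \leq -c/t+O(t^{-2})\). For large \(t\) we can drop the error term, after decreasing \(c\).

Now combine Lemma~\ref{subharmonic} with \eqref{symmetric}, \eqref{almostlinear} and \eqref{almostharmonic}:
\[
-Ct \leq \ang{\cL\phi,\psi}=j\ang{\cL\ell,\psi}+\ang{\phi-j\ell,\cL\psi} \leq -\frac{cj}{t}+\frac{C(m+t)}{t^2}.
\]
Hence \(j \leq C(t^2+m/t)\), and we take \(t=m^{1/3}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{precise}]
We have \(j_V \leq m\) in every type. With Lemmas~\ref{restrict}, \ref{half} and~\ref{twothirds}, this shows that \(j_V=O(m^\theta)\) for all \(V\). So (U) follows from Lemma~\ref{poles}.

Condition (L) is clear when \(\theta=0\), and it is Lemma~\ref{construction} when \(\theta\) is \(\frac23\) or \(1\). If \(\theta=\frac12\), take a parabolic \(V\), and let \(A\) and \(A-K_X\) be ample. The divisor \(V|_S\) is nef and nonzero, so Kodaira vanishing and Riemann--Roch give \(h^0(S,jV+A) \geq cj\). Since \(V\) is bounded above by a multiple of \(N\), Lemma~\ref{siegel} applies with \(e=2\).
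\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
By Lemma~\ref{reduction}, we may replace \(D\) by \(H+N\). For (1) we use a theorem of Nakayama~\cite[V.1.12]{nakayama}: if \(E\) is pseudoeffective and \(h^0(jE+A)\) is unbounded in \(j\) for some ample \(A\), then \(h^0(jE+A) \geq cj\) for sufficiently ample \(A\) and all large \(j\). Apply this to \(N|_S\), with \(A\) ranging over the multiples of a very ample divisor on \(X\). If \(h^0(S,jN+A)\) is bounded for all such \(A\), then Lemma~\ref{bounded} and \eqref{boundedcount} show that the growth exponent is \(d\). Otherwise Lemma~\ref{siegel} applies.

The first claim of (2) is Theorem~\ref{precise}. For the second, take the products of Examples~\ref{nodal}--\ref{products} with \(\P^{n-3}\). By the K\"unneth formula, this increases both the Iitaka dimension and the growth exponent of the anticanonical divisor by \(n-3\).
\end{proof}

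\begin{proof}[Proof of Theorem~\ref{threefolds}]
If \(\kappa(D)=3\), then \(D\) is big and \(\alpha=3\). If \(\kappa(D)=2\), the fiber \(S\) in Lemma~\ref{reduction} is a curve, so \(N=0\) and \(\alpha=2\). The case \(\kappa(D)=1\) is Theorem~\ref{general}(2). The five values are attained by Examples~\ref{nodal}--\ref{products} and by \(\P^3\).
\end{proof}

\begin{remark}
Let \(\nubdpp\), \(\kappa_\sigma\), \(\kappa_\sigma^\R\) and \(\kappa_\nu\) be the numerical dimensions discussed in~\cite{lesieutre}. All but \(\kappa_\sigma^\R\) are integers, and \(\kappa_\sigma^\R\) equals the growth exponent when the latter exists. They satisfy
\[
\kappa \leq \nubdpp \leq \kappa_\sigma \leq \kappa_\sigma^\R \leq \kappa_\nu;
\]
see \cite{lehmann} and \cite[\S 3]{choipark}. So in Examples~\ref{nodal} and~\ref{elliptic}, the divisor \(-K_X\) has \(\kappa=\nubdpp=\kappa_\sigma=1\), while \(\kappa_\nu \geq 2\). In particular, the equality \(\kappa=\nubdpp\) does not imply \(\kappa=\kappa_\nu\), a possibility raised in the introduction of~\cite{choipark}.
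\end{remark}

\begin{remark}
By~\cite{flt}, Theorem~\ref{threefolds} fails for general pseudoeffective \(\R\)-divisors. We have not been able to decide whether it extends to effective divisors with \(\kappa(D)=0\), or to all pseudoeffective Cartier divisors on threefolds. Our proof depends on the fibration \(f\), which is not available in those cases.
\end{remark}

\end{document}
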